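# Cryptography Does Not Take One-Round Private Aggregation Beyond Statistical Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shuffling, secure aggregation and pan-private streaming provide differential privacy without a curator who stores the raw data. The known exponential lower bounds for learning in these models assume a computationally unbounded adversary, so they do not apply to protocols that use cryptography. We prove, unconditionally, that cryptography does not overcome them. Every polynomial-size one-pass algorithm whose memory is *computationally* differentially private can be simulated, on independent samples, by polynomially many statistical queries. It follows that statistical query lower bounds for distribution-free and for agnostic learning apply to every one-round aggregation protocol that tolerates a constant fraction of corrupted users, even with an arbitrary trusted setup. In particular, the optimal lower bounds of Cheu and Ullman for selection and noisy parities hold against efficient adversaries with only a constant-factor loss. We also prove an exponential lower bound for noiseless parities under the uniform distribution. The restriction to one pass is necessary: with two passes, every finite class $C$ can be learned under pure pan-privacy from $\mathrm{poly}(\log|C|)$ examples.

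## 1 Introduction

We study what can be learned under differential privacy [DMNS06] when nobody is trusted to hold the data. The two extreme cases were settled by Kasiviswanathan et al. [KLN+11]. A trusted curator can privately learn any finite class $C$ from $O(\log|C|)$ examples, for fixed accuracy and privacy. In the *local* model, where each user randomizes her own record, learning is equivalent to learning from the *statistical queries* (SQs) of Kearns [Kea98]. The gap is exponential, since parities on $m$ bits require $2^{\Omega(m)}$ SQs.

Several models lie between these extremes. In the *shuffle* model [CSU+19, EFM+19] and in *secure aggregation* [SCR+11, BIK+17], an analyzer sees only the multiset, or the sum, of the users' messages. Such a protocol is *robust* if it stays private when a constant fraction of the users collude with the analyzer. A *pan-private* algorithm [DNP+10] reads the records one at a time and must stay private against an intruder who sees its memory once.

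Cheu and Ullman [CU21] proved that pan-private algorithms and robust shuffle protocols need $\Omega(2^{m/2})$ examples to learn parities agnostically, and $\Omega(\sqrt d)$ examples to select the best of $d$ attributes. Nissim and Yan [NY22] extended the first bound to distribution-free learning of noiseless parities.

These proofs bound the statistical distance between two distributions of the adversary's view. They give nothing when privacy is required only against efficient adversaries [MPRV09], because an encrypted view may determine the entire data set. Yet computational privacy is the guarantee that cryptographic implementations provide, and in nearby models it adds a great deal of power:

* It gives large gains in accuracy for two-party protocols [MMP+10].
* With interaction, secure computation can replace the curator [DKM+06].
* If no user colludes with the analyzer, one round of addition or shuffling suffices to compute any efficient function securely, under a standard assumption [HIKR23].

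This leaves open whether encryption, obfuscation or a trusted distribution of keys can give a robust one-round protocol, or a pan-private algorithm, the learning power of a curator.

### 1.1 Our Results

We answer this question in the negative. Our main result is a general simulation (Theorem 3.3).

> Let $M$ be a one-pass algorithm on $n$ records from a domain $X$. Suppose that its memory is $(\varepsilon,\delta)$-private against circuits polynomially larger than $M$, where $\varepsilon\le1$ and $\delta\le\alpha/(16n)$. Then for every distribution $P$, the output of $M$ on $n$ samples from $P$ can be reproduced, up to advantage $\alpha$ for efficient tests, using $O\big((\varepsilon n/\alpha)^2\log|X|\big)$ statistical queries of tolerance $\Omega\big(\alpha/(\varepsilon n)\big)$.

The theorem assumes nothing about the task or about the way in which $M$ uses cryptography. The accuracy of a hypothesis can be checked by a small circuit, so a computationally pan-private learner yields an SQ learner. The simulation preserves the number of samples up to a polynomial. It does not preserve running time.

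Section 5 shows that two features of the theorem are unavoidable, even for pure information-theoretic privacy. The dependence on $\log|X|$ is needed for an algorithm that reads a constant number of samples and outputs one bit (Theorem 5.2). A second pass over the data lets a pan-private algorithm agnostically learn every finite class from $\mathrm{poly}(\log|C|)$ examples (Theorem 5.3).

### 1.2 Overview of the Proof

The simulator maintains a distribution $Q$ that it hopes to use in place of $P$. Suppose that $M$ has read $i-1$ samples from $Q$ and then one record $x$. Its state is now a private randomization of $x$. Under information-theoretic privacy, the likelihood ratio of each state would be a bounded function of $x$, and hence a statistical query. Under computational privacy the likelihood ratios may be infinite.

However, the state matters only through the rest of the computation. Once the later records and coins are fixed, the rest of the computation is a small circuit. An intruder can copy the state and evaluate many such circuits on it. By a dense model argument, privacy against this intruder gives *bounded* functions that play the role of likelihood ratios for all continuations at once. These functions depend on $Q$ but not on the later records, so the simulator can find them without knowing $P$.

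A hybrid argument then gives a dichotomy. Either $M$ behaves on $Q$ as it does on $P$, or a random one of these functions has noticeably different means under $P$ and $Q$. In the second case a multiplicative update moves $Q$ closer to $P$ in relative entropy, and this cannot happen too often.

### 1.3 Applications to Shuffling and Secure Aggregation

Section 4 treats one-round protocols in which the users and the analyzer may receive arbitrarily correlated keys. This covers shuffle protocols with any number of messages, aggregation in any abelian group, and non-interactive secure computation [BGI+14]. For polynomial-size protocols that are computationally private against a constant fraction of corrupted users, we prove the following.

* Distribution-free PAC learning and agnostic learning are possible only for classes learnable from polynomially many SQs (Theorem 4.4). By [BFJ+94], this excludes decision trees and DNF formulas.
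* Finding which of $d$ orthogonal functions has correlation $\beta$ with the labels takes $\Omega(\sqrt d/(\varepsilon\beta))$ users (Theorem 4.5). This is the bound of [CU21], now against efficient adversaries.
* Identifying a noiseless parity from *uniform* examples takes exponentially many users (Theorem 4.6). This case is covered by neither [CU21] nor [NY22].

### 1.4 Relation to Earlier Work

The closest work is [CU21], whose order of hybrids we use in Lemma 3.2. The passage from robust shuffling to pan-privacy is due to Balcer et al. [BCJM21], and we adapt it to protocols with keys. Amin, Joseph and Mao [AJM20] showed that pure pan-privacy against *repeated* intrusions is equivalent to sequentially interactive local privacy. We assume privacy against one intrusion only.

Lemma 3.1 is a two-sided form of the dense model theorem [RTTV08], which Mironov et al. [MPRV09] connected to computational privacy. Obtaining queries by running an algorithm on the current hypothesis, and then moving the hypothesis along a violated query, is the technique of Feldman's characterizations of SQ complexity [Fel12, Fel17]. The multiplicative update appears in [HR10, Fel17]. Against unbounded adversaries, our simulation amounts to combining this technique with the hybrids of [CU21]. The new step is to replace likelihood ratios by functions that exist under computational privacy.

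For a trusted curator, the power of computational privacy was studied in [GKY11, BCV16]. The register used in Section 5 is adapted from Potechin's catalytic branching programs [Pot17].

## 2 Preliminaries

All domains are finite sets of bit strings. For a distribution $P$ on $X$ we write $P[\phi]=\mathbf E_{x\sim P}\,\phi(x)$, and $P^n$ denotes $n$ independent samples. Relative entropy $\mathrm{KL}$ uses natural logarithms. Throughout, $0<\varepsilon\le1$, so that $e^\varepsilon\le3$ and $e^\varepsilon-1\le2\varepsilon$.

### 2.1 Computational Differential Privacy

A *test* is a deterministic Boolean circuit with one output bit. For random strings $A$ and $B$, let $\Delta_t(A,B)$ be the maximum of $|\mathbf E\,T(A)-\mathbf E\,T(B)|$ over tests $T$ of size at most $t$. We write $A\approx^S_{\varepsilon,\delta}B$ if every test $T$ of size at most $S$ satisfies

$$\mathbf E\,T(A)\le e^\varepsilon\,\mathbf E\,T(B)+\delta\qquad\text{and}\qquad \mathbf E\,T(B)\le e^\varepsilon\,\mathbf E\,T(A)+\delta .$$

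The case $S=\infty$ gives ordinary differential privacy. The indistinguishability-based definition of [MPRV09] requires this relation for every polynomial $S$, with negligible $\delta$. It is implied by their simulation-based definition. As usual, adversaries are non-uniform.

### 2.2 Pan-Private Algorithms

An *online algorithm* $M$ with $n$ steps starts from a random state $s_0$. On input $x_1,\dots,x_n$ it computes $s_i=U_i(s_{i-1},x_i)$ for each $i$ and outputs $O(s_n)$. Here $U_1,\dots,U_n,O$ are circuits with independent coins, and their total size is the *size* of $M$. The distribution of $s_0$ is arbitrary and need not be efficiently samplable.

The algorithm is *$(\varepsilon,\delta,S)$-pan-private* if, for every $i$ and every two inputs that differ in one record, the two distributions of $(s_i,O(s_n))$ are related by $\approx^S_{\varepsilon,\delta}$. *Pure $\varepsilon$-pan-privacy* is the case $\delta=0$, $S=\infty$. Our lower bounds need only the following weaker property.

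**Definition 2.1.** $M$ is *$(\varepsilon,\delta,S)$-state-private* if for all $i\ge1$ and all $x_1,\dots,x_{i-1},x,x'\in X$,

$$s_i(x_1,\dots,x_{i-1},x)\ \approx^S_{\varepsilon,\delta}\ s_i(x_1,\dots,x_{i-1},x').$$

### 2.3 Statistical Queries and Learning

A statistical query of tolerance $\tau$ to $P$ is a function $\phi:X\to[-1,1]$. It is answered by an arbitrary number within $\tau$ of $P[\phi]$. SQ algorithms may be randomized and adaptive, and we count only their queries.

In learning problems $X=Z\times\{-1,1\}$ and $\mathrm{err}_P(h)=\Pr_{(z,b)\sim P}[h(z)\ne b]$. To *learn $C$ with excess error $\theta$* is to output $h$ with $\mathrm{err}_P(h)\le\min_{f\in C}\mathrm{err}_P(f)+\theta$. In *agnostic* learning the labels are arbitrary, and in *PAC* learning they are given by some $f\in C$. In both cases the marginal on $Z$ is either fixed and known, or arbitrary (*distribution-free*).

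A learner of size $L$ describes its hypothesis by $L$ bits, and we require the map $(h,z)\mapsto h(z)$ to have a circuit of size $L$. The success of such a learner is visible to small tests.

**Lemma 2.2.** For every $P$, every $a\geq 0$ and every $\xi\in(0,1]$, there is a test of size $O(L^2/\xi^2)$ that accepts every $h$ with $\mathrm{err}_P(h)\le a$ and rejects every $h$ with $\mathrm{err}_P(h)>a+\xi$.

**Proof.** By Hoeffding's inequality and a union bound, there is a list of $O(L/\xi^2)$ examples on which each of the $2^L$ hypotheses has empirical error within $\xi/2$ of its true error. The test contains this list and accepts when the empirical error is at most $a+\xi/2$. ∎

## 3 Simulating a Computationally Private Algorithm

### 3.1 Bounded Substitutes for Likelihood Ratios

We first show that a distribution which is computationally close to $\mu$ looks like a bounded reweighting of $\mu$ to any family of small circuits.

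**Lemma 3.1.** There is an absolute constant $c_0$ for which the following holds. Let $\mu,\nu$ be distributions on a finite set $\Sigma$. Let $\mathcal F$ be a family of tests on $\Sigma$ of size at most $\ell$, where $\ell\geq1$, and let $k\ge1$ be an integer. If $\nu\approx^S_{\varepsilon,\delta}\mu$ with $S\ge c_0k\ell$, then there is a function $g:\Sigma\to[e^{-\varepsilon},e^\varepsilon]$ such that

$$\big|\nu[f]-\mu[gf]\big|\le2\delta+3/\sqrt k\qquad\text{for all }f\in\mathcal F .$$

**Proof.** Let $\mathcal H$ be the convex hull of $\mathcal F\cup(-\mathcal F)$. Write $u_+=\max(u,0)$ and $u_-=\max(-u,0)$, and put

$$\Lambda(u)=\max_{e^{-\varepsilon}\le a\le e^\varepsilon}au=e^\varepsilon u_+-e^{-\varepsilon}u_- .$$

By the minimax theorem,

$$\min_g\max_{h\in\mathcal H}\big(\nu[h]-\mu[gh]\big)=\max_{h\in\mathcal H}\big(\nu[h]-\mu[\Lambda(h)]\big).$$

It therefore suffices to bound the right-hand side.

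Fix $h\in\mathcal H$ and write it as the mean of a distribution on $\mathcal F\cup(-\mathcal F)$. Let $\hat h$ be the average of $k$ independent draws from that distribution. For each outcome of the draws and each $u$, the events $\hat h>u$ and $\hat h<-u$ are decided by evaluating $k$ tests and counting. This takes $k\ell+O(k)\le c_0k\ell$ gates. Apply the hypothesis to these events and integrate over $u\in[0,1]$. We obtain

$$\nu[\hat h_+]\le e^\varepsilon\mu[\hat h_+]+\delta,\qquad \nu[\hat h_-]\ge e^{-\varepsilon}\mu[\hat h_-]-\delta .$$

Hence $\nu[\hat h]\le\mu[\Lambda(\hat h)]+2\delta$.

Now average over the draws. For every $s\in\Sigma$ we have $\mathbf E\,\hat h(s)=h(s)$ and $\mathbf E|\hat h(s)-h(s)|\le1/\sqrt k$. Since $\Lambda$ is $3$-Lipschitz, it follows that $\nu[h]\le\mu[\Lambda(h)]+2\delta+3/\sqrt k$. ∎

### 3.2 From a Private State to Queries

Consider an algorithm or protocol of size $L$ on $n$ records. For $\alpha\in(0,1)$ and $t\ge1$, we call its privacy parameters *$(\alpha,t)$-adequate* if

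$$\delta\le\frac{\alpha}{16n}\qquad\text{and}\qquad S\ge c_0\left\lceil(24n/\alpha)^2\right\rceil(L+t). \tag{1}$$

Condition (1) remains true when $n$ or $L$ decreases. If $n,L,t$ and $1/\alpha$ are polynomial in the security parameter, then standard computational privacy implies (1) for all large values of that parameter.

**Lemma 3.2.** Let $M$ be a state-private online algorithm with $n$ steps and $(\alpha,t)$-adequate parameters. For every distribution $Q$ on $X$ there is a distribution $\Phi_Q$ on functions $X\to[-1,1]$ such that, for every distribution $P$ on $X$,

$$\Delta_t\big(M(P^n),M(Q^n)\big)\le\frac\alpha2+2\varepsilon n\mathop{\mathbf E}_{\phi\sim\Phi_Q}\big|P[\phi]-Q[\phi]\big| .$$

**Proof.** Put $k=\lceil(24n/\alpha)^2\rceil$ and $\eta=2\delta+3/\sqrt k$. By (1), $\eta\le\alpha/(4n)$.

Let $\nu_{i,x}$ be the distribution of $s_i$ when $(x_1,\dots,x_{i-1})\sim Q^{i-1}$ and $x_i=x$. Fix any $x_0\in X$ and put $\mu_i=\nu_{i,x_0}$. Averaging the inequalities of Definition 2.1 over the first $i-1$ records gives $\nu_{i,x}\approx^S_{\varepsilon,\delta}\mu_i$ for every $x$.

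A *continuation* from time $i$ is specified by records $x_{i+1},\dots,x_n$, coins for $U_{i+1},\dots,U_n,O$, and a test $T$ of size at most $t$. It maps a state $s$ to the value of $T$ on the output that $M$ produces from $s_i=s$ with these records and coins. Every continuation is a test of size at most $L+t$.

Apply Lemma 3.1 to the family of all continuations from time $i$. For each $x$ we get a function $g_{i,x}$ with values in $[e^{-\varepsilon},e^\varepsilon]$ such that

$$\big|\nu_{i,x}[f]-\mu_i[g_{i,x}f]\big|\le\eta\qquad\text{for every continuation }f. \tag{2}$$

Define

$$\phi_{i,s}(x)=\frac{g_{i,x}(s)-1}{2\varepsilon}\in[-1,1].$$

Let $\Phi_Q$ be the distribution of $\phi_{i,s}$ for a uniform $i\in[n]$ and $s\sim\mu_i$. This definition does not involve $P$.

Now fix $P$ and a test $T$ of size at most $t$. Let $a_i$ be the probability that $T$ accepts the output of $M$ on an input drawn from $Q^i\times P^{n-i}$. The experiments defining $a_{i-1}$ and $a_i$ differ only in the distribution of $x_i$. In both, the later records and coins are independent of $s_i$, and they define a random continuation $f$ with the same distribution. Therefore

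$$a_{i-1}-a_i=\mathbf E_f\sum_x\big(P(x)-Q(x)\big)\,\nu_{i,x}[f].$$

Using (2) and $0\le f\le1$, we get

$$|a_{i-1}-a_i|\le2\eta+\mathop{\mathbf E}_{s\sim\mu_i}\Big|\sum_x\big(P(x)-Q(x)\big)g_{i,x}(s)\Big|=2\eta+2\varepsilon\mathop{\mathbf E}_{s\sim\mu_i}\big|P[\phi_{i,s}]-Q[\phi_{i,s}]\big| .$$

Summing over $i$ bounds $|a_0-a_n|$ as claimed, since $2n\eta\le\alpha/2$. ∎

### 3.3 The Simulation

We now use these queries to find a distribution on which $M$ behaves as it does on $P$.

**Theorem 3.3.** Let $M$ be a state-private online algorithm with $n$ steps and $(\alpha,t)$-adequate parameters. Let $Q_1$ be a distribution on $X$, let $R>0$, and put

$$\tau=\frac{\alpha}{6\varepsilon n},\qquad q=\left\lceil\frac{2R}{\tau^2}\right\rceil .$$

There is an SQ algorithm that, for every $P$ with $\mathrm{KL}(P\|Q_1)\le R$, makes $q$ queries of tolerance $\tau$ and finds a distribution $Q$ with

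$$\mathbf E\ \Delta_t\big(M(P^n),M(Q^n)\big)\le\alpha .$$

In particular, by running $M$ on $Q^n$ it obtains an output $y$ with $\Delta_t(y,M(P^n))\le\alpha$.

**Proof.** For $j=1,\dots,q$, the algorithm draws $\phi_j\sim\Phi_{Q_j}$, queries it and receives an answer $v_j$. It then sets

$$\lambda_j=v_j-Q_j[\phi_j],\qquad Q_{j+1}(x)=\frac{Q_j(x)\,e^{\lambda_j\phi_j(x)}}{Q_j[e^{\lambda_j\phi_j}]} .$$

At the end it returns $Q=Q_j$ for a uniformly random $j\in[q]$.

Let $d_j=P[\phi_j]-Q_j[\phi_j]$, so that $|\lambda_j-d_j|\le\tau$. By Hoeffding's lemma, $\ln Q_j[e^{\lambda_j\phi_j}]\le\lambda_jQ_j[\phi_j]+\lambda_j^2/2$. Hence

$$\mathrm{KL}(P\|Q_j)-\mathrm{KL}(P\|Q_{j+1})=\lambda_jP[\phi_j]-\ln Q_j[e^{\lambda_j\phi_j}]\ge\lambda_jd_j-\frac{\lambda_j^2}2\ge\frac{d_j^2-\tau^2}2 .$$

Relative entropy is nonnegative, so in every run $\sum_jd_j^2\le2R+q\tau^2\le2q\tau^2$. By the Cauchy–Schwarz inequality, $\frac1q\sum_j|d_j|\le\sqrt2\,\tau$.

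Conditioned on the first $j-1$ rounds, $\phi_j$ has distribution $\Phi_{Q_j}$. Lemma 3.2 therefore gives

$$\mathbf E\ \Delta_t\big(M(P^n),M(Q^n)\big)\le\frac\alpha2+2\varepsilon n\cdot\mathbf E\Big[\frac1q\sum_j|d_j|\Big]\le\frac\alpha2+\frac{\sqrt2\,\alpha}3\le\alpha .$$

The last assertion of the theorem follows by averaging over $Q$ for each fixed test. ∎

One can always take $Q_1$ uniform and $R=\ln|X|$. For learning under a fixed marginal, let $Q_1$ be that marginal with an independent uniform label. Then $R=\ln2$ suffices, and the size of the domain plays no role.

**Remark 3.4.** A query of tolerance $\tau\le1$ can be answered, with failure probability $\alpha/q$, by randomized response on $O(\log(2q/\alpha)/(\varepsilon\tau)^2)$ fresh users (cf. [KLN+11]). So $M$ can be replaced by a sequentially interactive local protocol with $\mathrm{poly}(n,\log|X|,1/\alpha,1/\varepsilon)$ users and *pure, information-theoretic* privacy.

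## 4 Applications to One-Round Aggregation

### 4.1 Definition of the Model

A *one-round aggregation protocol* $\Pi$ for $n$ users runs as follows.

1. A trusted setup draws keys $(\kappa_0,\kappa_1,\dots,\kappa_n)$ from an arbitrary joint distribution, independently of the data.
2. User $i$ computes a message $w_i=R_i(\kappa_i,x_i)$, using private coins.
3. The analyzer outputs $A(\kappa_0,\ w_1\oplus\dots\oplus w_n)$, where $\oplus$ is a commutative and associative operation with an identity.

Union of multisets, represented as sorted lists, gives the shuffle model. Addition in a group gives secure aggregation. Users who attach their names to their messages can also send them in the clear. The *size* of $\Pi$ is the total size of the circuits for $R_1,\dots,R_n$, for $A$ and for $n$ applications of $\oplus$.

The view of the analyzer in collusion with a set $B$ of users is

$$V_B=\Big(\kappa_0,\ (\kappa_i)_{i\in B},\ \bigoplus_{i\notin B}w_i\Big).$$

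**Definition 4.1.** Let $0<\gamma<1$. The protocol is *$\gamma$-robustly $(\varepsilon,\delta,S)$-private* if, for every $B$ with $|B|\le\gamma n$ and every two inputs that differ in one record outside $B$, the two distributions of $V_B$ are related by $\approx^S_{\varepsilon,\delta}$.

Corruptions here are passive and are chosen in advance. This only strengthens our lower bounds.

### 4.2 Reduction to Online Algorithms

**Lemma 4.2.** Let $\Pi$ be a $\gamma$-robustly $(\varepsilon,\delta,S)$-private protocol of size $L$. Fix a set $B$ of at most $\gamma n+1$ users and a distribution for the records outside $B$. Then there is an $(\varepsilon,\delta,S)$-state-private online algorithm $M_B$ of size at most $L$ that reads the records in $B$ and has the same output distribution as $\Pi$.

**Proof.** To form $s_0$, run the setup, draw the records outside $B$ and store $V_B$. On reading the record of a user in $B$, compute her message, add it to the aggregate and erase her key. At the end, apply $A$.

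After step $i\ge1$ the state is $V_{B'}$, where $B'$ is the set of users not yet read. We have $|B'|\le|B|-1\le\gamma n$, and the user just read lies outside $B'$. So Definition 4.1 gives state privacy for every fixed choice of the records outside $B$. Averaging over these records preserves it. ∎

For a known distribution $P_0$ we write $P_\beta=(1-\beta)P_0+\beta P$.

**Theorem 4.3.** Let $\Pi$ be $\gamma$-robustly private with $(\alpha,t)$-adequate parameters, and let $0<\beta\le\alpha\gamma$. Let $Q_1,R,\tau,q$ be as in Theorem 3.3. There is an SQ algorithm that, for every $P$ with $\mathrm{KL}(P\|Q_1)\le R$, makes at most $q$ queries of tolerance $\tau$ to $P$ and produces $y$ with $\Delta_t\big(y,\Pi(P_\beta^n)\big)\le2\alpha$.

**Proof.** A sample from $P_\beta^n$ can be drawn in two stages. First put each user into a set $B$ independently with probability $\beta$. Then give the users in $B$ samples from $P$ and the others samples from $P_0$.

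The SQ algorithm draws $B$ itself. By Markov's inequality, $|B|>\gamma n$ with probability at most $\beta/\gamma\le\alpha$, and in this case the output is arbitrary. Otherwise it applies Theorem 3.3 to $M_B$, with the outside records drawn from $P_0$. If $B$ is empty it simply runs $\Pi$. For each such $B$, the advantage of any test of size $t$ is at most $\alpha$. ∎

### 4.3 Learning

Mixing with a suitable $P_0$ changes the excess error only by a factor of $\beta$. This gives the following consequence.

**Theorem 4.4.** There is an absolute constant $c_1$ for which the following holds. Suppose that a learner of size $L$ on $n$ examples learns $C$ with excess error $\theta\in(0,1)$ and success probability $9/10$. Suppose that its privacy parameters are $(1/10,\ c_1L^2/\theta^2)$-adequate, and that it is of one of these kinds:

* (a) a pan-private PAC or agnostic learner, distribution-free or for a fixed marginal (here put $\gamma=1$);
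* (b) a $\gamma$-robustly private agnostic learner, distribution-free or for a fixed marginal;
* (c) a $\gamma$-robustly private distribution-free PAC learner.

Then $C$ is SQ learnable in the same setting, with excess error $22\theta/\gamma$ and success probability $7/10$. The SQ learner makes $O(1+\varepsilon^2n^2\log|X|)$ queries of tolerance $\min\{\theta,1/(60\varepsilon n)\}$. For a fixed marginal, $O(1+\varepsilon^2n^2)$ queries suffice.

**Proof.** Take $\alpha=1/10$, and choose $c_1$ so that the tests of Lemma 2.2 with $\xi=\theta$ have size at most $c_1L^2/\theta^2$. In case (a), apply Theorem 3.3. By Lemma 2.2, the simulated hypothesis has excess error at most $2\theta$ with probability at least $8/10$.

In the other two cases apply Theorem 4.3 with $\beta=\gamma/10$.

In case (b), let $P_0$ have a uniform label that is independent of the point. Its marginal is the fixed one if there is one, and is arbitrary otherwise. Then $P_\beta$ is a legal input distribution, and for every $h$,

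$$\mathrm{err}_{P_\beta}(h)=\frac{1-\beta}2+\beta\,\mathrm{err}_P(h).$$

So with probability at least $9/10$, the output of $\Pi(P_\beta^n)$ has excess error at most $\theta/\beta$ under $P$. By Lemma 2.2, with probability at least $7/10$ the simulated hypothesis has excess error at most $\theta/\beta+\theta\le20\theta/\gamma$.

In case (c), fix a point $z_0$ and let $P_0$ be the point mass on $(z_0,b)$. If $b$ is the target's value at $z_0$, then $P_\beta$ is labeled by the target and $\mathrm{err}_{P_\beta}(h)\ge\beta\,\mathrm{err}_P(h)$. The argument for case (b) then gives error at most $20\theta/\gamma$. Run the simulation for both values of $b$, estimate the two errors with tolerance $\theta$, and keep the hypothesis with the smaller estimate. This adds at most $2\theta$ to the error. ∎

### 4.4 Selection and Parities

For specific problems, Lemma 3.2 gives sharper bounds than the full simulation. Let $f_1,\dots,f_d:Z\to\{-1,1\}$, with $d\ge2$, be pairwise orthogonal under a distribution $D$. Let $P^{(j)}$ be the distribution of $(z,f_j(z))$ for $z\sim D$. Let $P_0$ have marginal $D$ and an independent uniform label. Put $P^{(j)}_\beta=(1-\beta)P_0+\beta P^{(j)}$.

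In this subsection, $t=O(L)$ is large enough for a test to compare the output with a fixed string.

**Theorem 4.5.** Consider a pan-private algorithm with $0<\beta\le1$, or a $\gamma$-robustly private protocol with $0<\beta\le\gamma/10$. Suppose that its parameters are $(1/10,t)$-adequate. Suppose also that for every $j$, given $n$ samples from $P^{(j)}_\beta$, it outputs $j$ with probability at least $9/10$. Then

$$n\ge\frac{\sqrt d}{8\varepsilon\beta}.$$

**Proof.** For a query $\phi$, put $\psi(z)=(\phi(z,1)-\phi(z,-1))/2$. Then $P^{(j)}[\phi]-P_0[\phi]=D[f_j\psi]$. The inequalities of Bessel and Cauchy–Schwarz give

$$\frac1d\sum_j\big|P^{(j)}[\phi]-P_0[\phi]\big|\le\frac1{\sqrt d}. \tag{3}$$

Let $\Gamma$ be the average over $j$ of the distance $\Delta_t$ between the outputs on $P^{(j)}_\beta$ and on $P_0$. The tests "the output is $j$" show that $\Gamma\ge9/10-1/d\ge2/5$.

For a pan-private algorithm, apply Lemma 3.2 with $Q=P_0$. Since $\Phi_{P_0}$ does not depend on $j$, (3) gives $\Gamma\le1/20+2\varepsilon\beta n/\sqrt d$.

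For a protocol, draw $B$ as in Theorem 4.3. When $|B|\le\gamma n$, apply Lemma 3.2 to $M_B$ with $Q=P_0$ and $P=P^{(j)}$. Since $\mathbf E|B|=\beta n$, we get $\Gamma\le1/10+1/20+2\varepsilon\beta n/\sqrt d$.

In both cases $2\varepsilon\beta n/\sqrt d\ge1/4$. ∎

Taking the $f_j$ to be the coordinates of the uniform cube gives the selection problem. Taking all parities on $m$ bits gives $n=\Omega(2^{m/2}/(\varepsilon\beta))$. For constant $\varepsilon$, $\beta$ and $\gamma$, both bounds are matched up to logarithmic factors by protocols that use no cryptography [CU21].

Theorem 4.4 omits robust PAC learning under a fixed marginal, since there the mixture $P_\beta$ need not be a legal input. For parities a different sequence of hybrids works. We now write labels as bits, and let $P_s$ be the uniform distribution on the subspace $\{(z,\langle s,z\rangle):z\in\mathbb F_2^m\}$.

**Theorem 4.6.** Let $m\ge2$, $J=\lceil1/\gamma\rceil$ and $r=\lfloor(m-2)/J\rfloor$. Let $\Pi$ be $\gamma$-robustly private with $(1/(10J),t)$-adequate parameters. If $\Pi(P_s^n)$ outputs $s$ with probability at least $9/10$ for every $s\in\mathbb F_2^m$, then $n\ge2^{r/2}/(10\varepsilon)$.

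**Proof.** Partition the users into blocks $B_1,\dots,B_J$, each of size at most $\lceil n/J\rceil\le\gamma n+1$. Choose $s$ uniformly. For each $j$ draw $r$ independent vectors from $P_s$, and let $W_j$ be the distribution of a uniformly random linear combination of these vectors.

For fixed $s$, the $2^r-1$ combinations with nonzero coefficient vector are pairwise independent, and each has distribution $P_s$. Hence for every fixed query $\phi$,

$$\mathbf E\,\big|W_j[\phi]-P_s[\phi]\big|\le2\cdot2^{-r}+2^{-r/2}\le3\cdot2^{-r/2}. \tag{4}$$

Let $p_j$ be the probability that $\Pi$ outputs $s$ when the blocks $B_1,\dots,B_j$ receive independent samples from $W_1,\dots,W_j$ respectively, and the other blocks receive samples from $P_s$. By assumption $p_0\ge9/10$.

To compare $p_{j-1}$ with $p_j$, fix $s$ and $W_1,\dots,W_{j-1}$. Apply Lemma 3.2 to $M_{B_j}$ with $Q=P_s$ and $P=W_j$. The distribution $\Phi_Q$ does not depend on $W_j$, so (4) gives

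$$|p_{j-1}-p_j|\le\frac1{20J}+6\varepsilon|B_j|\,2^{-r/2}.$$

In the last experiment, the input depends on $s$ only through the labels of $Jr$ points that are independent of $s$. Thus $p_J\le2^{Jr-m}\le1/4$. Summing over $j$ gives $6\varepsilon n2^{-r/2}\ge9/10-1/4-1/20=3/5$. ∎

## 5 Limits of the Simulation

The algorithms in this section have pure information-theoretic privacy. We place no restriction on their time or memory.

### 5.1 A Private Register

Identify $X$ with a cyclic group, and let $f:X^w\to\{0,1\}$. Let $\xi,\xi'$ be independent bits, each of which is $e^{\varepsilon/2}$ times as likely to be $0$ as to be $1$. Put

$$\rho=\mathbf E(-1)^{\xi+\xi'}=\tanh^2(\varepsilon/4)=\Theta(\varepsilon^2).$$

A *register for $f$* stores a function $g:X^w\to\{0,1\}$ and a bit $c$. It reads two tuples $x,x'\in X^w$, one record at a time. All sums of bits are modulo $2$.

1. Set $g$ to a uniformly random function $g_0$, and set $c=g_0(0)+\xi$.
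2. On reading $x_j$, replace $g$ by the function $z\mapsto g(z_1,\dots,z_j-x_j,\dots,z_w)$.
3. After all of $x$ has been read, replace $g$ by $g+f$.
4. On reading $x'_j$, replace $g$ by the function $z\mapsto g(z_1,\dots,z_j+x'_j,\dots,z_w)$.
5. Release $b=c+g(0)+\xi'$, and erase $g$ and $c$.

**Lemma 5.1.** If $x=x'$, then $b=f(x)+\xi+\xi'$. Otherwise $b$ is uniform. Moreover, let $(g,c)$ be the contents of the register at any fixed moment. Then changing the inputs multiplies the probability of each value of $(g,c,b)$ by at most $e^\varepsilon$.

**Proof.** After step 3 we have $g(z)=g_0(z-x)+f(z)$. After step 4 we have $g(0)=g_0(x'-x)+f(x')$. Hence

$$b=f(x')+g_0(0)+g_0(x'-x)+\xi+\xi',$$

which proves the first two claims.

For fixed inputs, the current $g$ is the image of $g_0$ under a bijection, so it is uniform. Given $g$, the bit $c$ is a determined bit plus $\xi$. Given $(g,c)$, the bit $b$ is a determined bit plus $\xi'$. A change of the inputs multiplies each of these two conditional probabilities by at most $e^{\varepsilon/2}$. ∎

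### 5.2 The Size of the Domain

For approximate privacy, a gap between shuffle and local protocols that grows with the domain is known from histograms [BC20]. For pan-private algorithms such a gap appears even with pure privacy and one output bit. Let $X=\{0,1\}^{m+1}$. For $u,v\in\{0,1\}^m$, let $P_{u,v}$ be uniform on the two strings $0u$ and $1v$.

**Theorem 5.2.** There is a pure $\varepsilon$-pan-private algorithm that computes $\langle u,v\rangle\bmod2$ with probability $9/10$ from $O(\varepsilon^{-4})$ samples of $P_{u,v}$. Any SQ algorithm of tolerance $\tau\le1$ that computes it with probability $2/3$ makes $\Omega(m/\log(2/\tau))$ queries.

**Proof.** Take $w=2$. Put $f(0u,1v)=\langle u,v\rangle\bmod2$ for all $u$ and $v$, and put $f=0$ on all other pairs. Feed four samples to a register. We have $x=x'$ with probability $1/4$, and in that case $x=(0u,1v)$ with probability $1/4$. By Lemma 5.1,

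$$\mathbf E(-1)^b=\frac\rho{16}\Big(3+(-1)^{\langle u,v\rangle}\Big).$$

So the bits released by $O(\rho^{-2})$ independent registers determine the answer with probability $9/10$. Each record enters only one register, and pan-privacy follows from Lemma 5.1.

For the lower bound, let two parties with shared randomness hold $u$ and $v$. They can answer a query $\phi$ by exchanging $\phi(0u)$ and $\phi(1v)$, rounded to multiples of $\tau$. This takes $O(\log(2/\tau))$ bits. The claim follows because inner product modulo $2$ has randomized communication complexity $\Omega(m)$ [CG88]. ∎

### 5.3 Two Passes

A *two-pass* algorithm reads $x_1,\dots,x_n$ and then reads the same sequence again. Pan-privacy is defined as before. The intruder may choose any of the $2n$ moments, and a changed record is changed in both passes.

**Theorem 5.3.** Let $C$ be a finite class with $|C|\ge2$, and put $\ell=\lceil\log_2|C|\rceil$. For every $\theta\in(0,1)$ there is a two-pass, pure $\varepsilon$-pan-private, distribution-free agnostic learner for $C$. It has excess error $\theta$ and success probability $9/10$, and it uses $O\big(\ell^4\log(2\ell)/(\theta^2\varepsilon^4)\big)$ examples.

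**Proof.** Choose $w=O(\ell^3/\theta^2)$ so that, with probability at least $9/10$, a batch of $w$ examples estimates the error of every member of $C$ to within $\theta/(2\ell)$. Divide the input into $\ell$ consecutive stages, each consisting of $N=O(\rho^{-2}\log(2\ell))$ batches. Give each batch its own register. In the first pass perform steps 1 and 2 for all registers. These steps do not involve $f$.

In the second pass maintain a set of candidates, initially $C$. At the start of a stage, split this set as evenly as possible into $C_0$ and $C_1$. Let $f$ map a batch to the index of a part that contains a candidate of least empirical error. Perform steps 3–5 with this $f$ for the registers of the stage, and keep the part named by the majority of the released bits. A stage that begins with only one candidate leaves the set unchanged and uses $f=0$. After $\ell$ stages one candidate remains, and it is the output.

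Suppose that the least true errors in $C_0$ and $C_1$ differ by more than $\theta/\ell$. The batches of this stage are independent of the earlier stages, so $f$ names the better part with probability at least $9/10$ on each of them. By Lemma 5.1, the released bits name it independently, each with probability at least $1/2+2\rho/5$. For a suitable constant in $N$, the majority is wrong with probability at most $1/(10\ell)$. Hence with probability at least $9/10$, no stage increases the least error of a candidate by more than $\theta/\ell$.

For privacy, consider the register that reads the changed record, and fix the coins of all other registers. The function $f$ used by this register depends only on earlier stages, so it is the same for both inputs. The state at the moment of intrusion and the final output are then a function of this register's released bit $b$ and of its current contents $(g,c)$, if these have not yet been erased. This function is the same for both inputs. Lemma 5.1 completes the proof. ∎

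Thus noisy parities are learnable from polynomially many examples with two passes and no cryptography. By Theorem 4.5, no polynomial-size algorithm learns them with one pass, whatever cryptography it uses.

## 6 Discussion and Further Work

The simulation rests on the intruder's ability to copy a state and continue the computation in many ways. The known ways around our lower bounds take this ability away. They either forbid collusion between the users and the analyzer [HIKR23] or let the users speak a second time [BHNS20].

Three questions remain open. First, our simulator stores a distribution on $X$ and solves a large zero-sum game, so it transfers lower bounds on the number of queries and not on time. We do not know natural conditions under which it can be made efficient. Second, the attack implicit in Lemma 3.1 is non-uniform, and we do not know whether privacy against uniform adversaries suffices. Third, for robust PAC learning under a fixed marginal we have treated only parities. The proof of Theorem 4.6 uses their linear structure, and we make no claim there for other classes.
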